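\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Discrete or dense groups of diffeomorphisms]{Generic pairs of diffeomorphisms generate discrete or dense groups}
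\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on any closed connected manifold a generic pair of diffeomorphisms close to the identity generates a dense subgroup of the identity component of the diffeomorphism group. More generally, the group generated by a generic pair is either discrete or has this component in its closure. We apply the results to show that robust minimality and stable ergodicity are open and dense among non-discrete actions.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the group generated by a typical pair of diffeomorphisms. Homburg and Nassiri \cite{HN} constructed, on every closed manifold, two diffeomorphisms whose iterated function system is $C^1$ robustly minimal: all orbits are dense, and they remain so after $C^1$ small perturbations of the generators. These examples are designed for the purpose. They leave open how common such behaviour is, and what can be said about a pair that is simply given.

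Let $M$ be a closed connected smooth manifold of dimension $d\geq1$. Write $\Diff^r_0(M)$ for the identity component of $\Diff^r(M)$. Fix $k\ge2$. For a tuple $F=(f_1,\dots,f_k)$ of diffeomorphisms, denote by $\Gamma_F$ the group that it generates. A property is \emph{generic} in an open set of tuples if it holds on a residual subset.

Our first result is the following.

\begin{maintheorem}\label{thm A}
There is a $C^2$ neighborhood $U$ of the identity with the following property. For every $r\in\{2,3,\dots,\infty\}$, a $C^r$ generic tuple of $k\ge 2$ elements of $U\cap\Diff^r(M)$ generates a dense subgroup of $\Diff^r_0(M)$.
\end{maintheorem}

One generator is not enough, since the closure of a cyclic group is abelian. Inverses are needed as well, because pairs with a common trapping region form an open set that accumulates on the identity.

Far from the identity there may be open sets of tuples that generate discrete groups, for instance the perturbations of a classical Schottky group on a sphere. Generically this is the only obstruction. Let $\cN\subset\Diff^\infty(M)^k$ be the set of tuples that do \emph{not} freely generate a discrete subgroup of $\Diff^\infty(M)$.

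\begin{maintheorem}\label{thm B}
For every $M$ and $k\geq 2$:
\begin{enumerate}
\item the set $\cN$ is open;
\item for generic $F\in\cN$, the closure of $\Gamma_F$ contains $\Diff^\infty_0(M)$;
\item the tuples that satisfy a nontrivial relation are dense in $\cN$.
\end{enumerate}
\end{maintheorem}

Besides the tuples near the identity, $\cN$ contains a neighborhood of every tuple of isometries. It also contains a neighborhood of $(\id,g)$ for every $g$, so that only one of the two generators has to be close to the identity.

An iterated function system is \emph{stably ergodic} if, for all $C^1$ close generators of class $C^{1+\alpha}$, every invariant measurable set has zero or full Lebesgue measure. No measure is assumed to be preserved.

\begin{maincorollary}\label{cor C}
For an open and dense set of tuples in $\cN$, and in each of the spaces of Theorem~\ref{thm A}, the iterated function system generated by $f_1^{\pm1},\dots,f_k^{\pm1}$ is $C^1$ robustly minimal and stably ergodic. No tuple in $\cN$ is structurally stable.
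\end{maincorollary}

Theorem~\ref{thm A} is the counterpart of Kuranishi's theorem on dense subgroups of semisimple Lie groups \cite{Ku,BG}. Part (3) of Theorem~\ref{thm B} is the counterpart of Glutsyuk's theorem on the instability of non-discrete free subgroups of Lie groups \cite{Gl}. For diffeomorphisms, Ghys \cite{Gh93} proved that iterated commutators of analytic maps near the identity converge to the identity. Nakai \cite{Na}, Rebelo \cite{Re} and Loray and Rebelo \cite{LR} found local flows in the closure of non-discrete groups and pseudogroups, in dimension one or in the holomorphic setting. Those flows come from a renormalization at a fixed point and are defined only on part of the manifold.

Generic iterated function systems have been studied on the circle \cite{KKO} and for area-preserving maps of surfaces \cite{KN}; see \cite{DD,DDZ} for conjectures and recent results in the volume-preserving case. Fakhari, Nassiri and Rajabzadeh \cite{FNR} constructed stably ergodic pairs on every closed manifold. They also obtained robust minimality and stable ergodicity for generic pairs of matrices near the identity acting on spheres. We are not aware of a published result that determines the closure of a generic non-discrete group of diffeomorphisms, or that gives Corollary~\ref{cor C} for $d\geq2$. We do not prove that density of $\Gamma_F$ is itself an open property, and we do not treat volume-preserving or symplectic maps.

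The proof goes through an exact relation. If two words are close to the identity, their products of length $L$ are exponentially many, while their derivatives grow very slowly. Two such products must therefore have almost the same jet at a given point. If the resulting loop has an edge to which it does not come back, a perturbation at that edge makes the loop equal to the identity on a ball. The difficulty is to find such edges, and to ensure that this tiny ball meets every orbit. Both are achieved by random perturbations at a sequence of scales. Commutators then turn the local relation into a global one, and breaking the global relation produces diffeomorphisms with small support.

Section~\ref{s:words} collects facts about words. Section~\ref{s:paths} constructs paths without close returns, and Section~\ref{s:loop} constructs the loop. The theorems are proved in Section~\ref{s:proof}, and the corollary in Section~\ref{s:appl}.

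\section{Words close to the identity}\label{s:words}

\subsection{Notation}
We regard $M$ as a submanifold of some $\R^D$, with the induced Riemannian distance $\dist$, and write $\|\cdot\|_j$ for the $C^j$ norm of maps $M\to\R^D$. Put $G=\Diff^\infty(M)$ and $G_0=\Diff_0^\infty(M)$.

Let $\FF$ be the free group on the \emph{symbols} $\sff_1,\dots,\sff_k$. A word $w\in\FF$ of length $|w|$ defines a diffeomorphism $w_F$, and we write $wx$ for $w_F(x)$ when the tuple is clear. Words are reduced and are read from right to left, so that the first symbol is applied first. The \emph{path} of $w$ from $x$ is the sequence of \emph{vertices} $vx$, where $v$ runs through the initial segments of $w$.

Suppose that $f_i$ is replaced by $f_ih$, with $h$ supported in a set $\Omega$. A step by $\sff_i$ can change only if it starts in $\Omega$, and a step by $\sff_i^{-1}$ only if it ends in $\Omega$. In particular, a path with no vertex in $\Omega$ is unchanged.

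We use three facts about $\FF$.
\begin{itemize}
\item Two non-commuting elements freely generate a free group.
\item The centralizer $Z$ of a nontrivial element is cyclic, and $Z\cap cZc^{-1}\ne\{1\}$ implies $c\in Z$.
\item A coset of a cyclic subgroup has at most $4n+1$ elements of length at most $n$.
\end{itemize}

\subsection{Commutators}
The first lemma is the smooth version of Ghys' argument \cite{Gh93}. For the circle see \cite{ER} and the discussion in \cite{DKN}.

\begin{lemma}\label{l:zass}
There is a neighborhood $U$ of the identity in $\Diff^2_0(M)$ such that, for $c_0,c_1\in U\cap G$, the sequence $c_{n+1}=[c_n,c_{n-1}]$ converges to the identity in $G$.
\end{lemma}

\begin{proof}
Write $c_n=\id+\alpha_n$, and let $e_n,e_n',e_n''$ be the $C^0$, $C^1$ and $C^2$ norms of $\alpha_n$. We have
\[
c_nc_{n-1}-c_{n-1}c_n=(\alpha_n\circ c_{n-1}-\alpha_n)-(\alpha_{n-1}\circ c_n-\alpha_{n-1}).
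\]
Together with the chain rule and interpolation, this gives a constant $K$ such that, as long as $e'_n$ and $e'_{n-1}$ are small,
\[
e_{n+1}\le K(e_ne'_{n-1}+e_{n-1}e'_n),\qquad e''_{n+1}\le K(e''_n+e''_{n-1}),\qquad e'_n\le K\sqrt{e_ne''_n}.
\]
Let $A=2K>1$, and let $\eta>0$ be small, with $2K^2A^6\eta\le1$. If $e''_0,e''_1<\eta A^{-3}$, induction gives
\[
e_n\le\eta A^{-3n},\qquad e''_n\le \eta A^n,\qquad e'_n\le K\eta A^{-n}.
\]
The first inequality of the recursion then shows that $e_n$ decays faster than any exponential. Since the $C^1$ norms are bounded, the tame estimates for compositions and inverses \cite{Ha} give $\|c_{n+1}\|_j\le K_j(\|c_n\|_j+\|c_{n-1}\|_j)$. So every $C^j$ norm grows at most exponentially, and interpolation concludes the proof.
\end{proof}

\begin{lemma}\label{l:letters}
A tuple $F$ belongs to $\cN$ if and only if two non-commuting words take values in $U$. In that case:
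\begin{enumerate}
\item there are pairs of non-commuting words with values arbitrarily close to the identity;
\item for any $\eps>0$ there are words $a$, which begins and ends with $\sff_1$, and $b$, which begins and ends with $\sff_2$, such that $a_F^{\pm1}$ and $b_F^{\pm1}$ have Lipschitz constants less than $e^\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $F\in\cN$, there are words $c\ne1$ with $c_F$ arbitrarily close to the identity, possibly equal to it. Such a word does not commute with both $\sff_1c\sff_1^{-1}$ and $\sff_2c\sff_2^{-1}$, and these conjugates are also close to the identity. Conversely, start the sequence of Lemma~\ref{l:zass} from two non-commuting words with values in $U$. Consecutive terms do not commute, and their values tend to the identity. This proves the equivalence and (1).

For (2), take $c\neq 1$ with $c_F$ very close to the identity, and let $\zeta\in\{\sff_1^{\pm1},\sff_2^{\pm1}\}$. Conjugating $c$ by a word of length at most three, we get a word $c_\zeta$ that begins with $\zeta$ and ends with $\zeta^{-1}$. Put $a=c_{\sff_1^{-1}}c_{\sff_1}$ and $b=c_{\sff_2^{-1}}c_{\sff_2}$.
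\end{proof}

In particular $\cN$ is open, which is part (1) of Theorem~\ref{thm B}.

\subsection{Generic stabilizers}
The next lemma refines the well-known fact that a generic tuple generates a free group (compare \cite{Gh01}).

\begin{lemma}\label{l:stab}
For generic $F\in G^k$, the stabilizer in $\FF$ of every point of $M$ is trivial or cyclic, and every word $w\ne1$ has at most countably many fixed points.
\end{lemma}

\begin{proof}
The stabilizer of $x$ is the fundamental group of the orbit of $x$, viewed as a graph with an edge labelled $i$ from $y$ to $f_i(y)$. Fix a finite connected labelled graph with $V$ vertices and $E$ edges, in which distinct edges with the same label have distinct sources. Its embeddings in orbits are the solutions of $dE$ equations in the space of $V$ distinct points of $M$. The generators can be perturbed independently at distinct points. So, by the transversality theorem, for generic $F$ the solutions form a manifold of dimension $d(V-E)$, for each of the countably many graphs. Hence no orbit contains two independent cycles, and only countably many orbits contain a cycle.
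\end{proof}

\section{Paths without close returns}\label{s:paths}

\subsection{Notations and definitions}
Throughout this section we fix $F\in\cN$, an integer $S\ge3$, a number $0<\eps<1$, and words $a,b$ as in Lemma~\ref{l:letters}. We call $a$ and $b$ \emph{letters}, and put $\ell=\max(|a|,|b|)$. Let $\cA^L$ be the set of products of $L$ letters. These products involve no cancellation and are pairwise distinct. For $w\in\cA^L$ we write $w|_t$ for the product of its first $t$ letters. The uniform probability on $\cA^L$ is denoted by $\PP$.

Let $\cV=\{F':\|F'-F\|_S\le\tau\}$, where $\tau>0$ is so small that the letters and their inverses are $e^\eps$-Lipschitz for all tuples in $\cV$.

We write $C$ for positive constants that depend only on $M$ and $S$ and may change from line to line. It is important that they do not depend on $\eps$, $a$ or $b$. We also fix a large constant $C_0\ge2/\tau$, which may depend on all the data above. For $L\ge1$ and $0<\rho\le1$ put
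\[
\Lambda=\Lambda(L,\rho)=C_0Le^{\eps L}/\rho .
\]
Let $v$ be a subword of an element of $\cA^L$, or the inverse of such a subword. It consists of at most $L$ letters and two incomplete ones. The chain rule and a telescoping sum give, for $F',F''\in\cV$,
\begin{equation}\label{e:bounds}
\|v_{F'}\|_S\le\Lambda^C,\qquad \|v_{F'}-v_{F''}\|_j\le\Lambda^C\|F'-F''\|_j\quad(j=0,1).
\end{equation}
For $j=0$ the tuple $F''$ may be arbitrary, since only Lipschitz constants for $F'$ are used.

We shall follow both single points and pairs of points. So let $p\in\{1,2\}$, and let words act diagonally on $M^p\subset\R^{pD}$.

\begin{definition}
Fix a tuple, a point $x=(x_e)_{e\le p}\in M^p$ and a word $w\in\cA^L$. Label the vertex $vx_e$ by $(v,e)$, where $v$ is an initial segment of $w$. A time $t\in\{0,\dots,L-1\}$ is \emph{$\rho$-isolated} if, for each $e$, the vertex labelled $(w|_t,e)$ is at distance greater than $\rho$ from all vertices with other labels. The word $w$ is \emph{$\rho$-good} for $x$ if at least $0.99L$ times are $\rho$-isolated.
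\end{definition}

\begin{definition}
Put $N=32d$. A \emph{$\rho$-comb} at $x$ is a list of words $w_0,\dots,w_N\in\cA^L$ for which there are times $t_1<\dots<t_N$ such that:
\begin{enumerate}
\item $w_i$ has the same first $t_i$ letters as $w_0$, and the next letter is different;
\item every $t_i$ is $\rho$-isolated for all the words $w_0,\dots,w_N$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l:comb}
If $L$ is large in terms of $d$, any set of at least $2^{L/2}$ words that are $\rho$-good for $x$ contains a $\rho$-comb at $x$.
\end{lemma}

\begin{proof}
There are at most $2^{0.09L}$ possible sets of non-isolated times, and at most $2^{0.01L}$ choices for the letters that follow these times. So at least $2^{0.4L}$ of the words have the same isolated times and can branch from each other only at those times. A binary tree with at least $2^N$ leaves has a leaf whose path from the root passes through at least $N$ branch points. Take this leaf as $w_0$, and choose $w_i$ in the other branch at the $i$-th branch point.
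\end{proof}

\subsection{General position}
The endpoints of a comb can be moved independently. The next lemma does this for many combs at once. The use of random perturbations together with a union bound over a fine net is in the spirit of Kaloshin and Hunt \cite{KH}.

Given $\sigma>0$, a \emph{test} is a $\rho$-comb at a point $x\in M^p$ whose endpoints $w_ix$ lie within $\sigma^{1/2}$ of $w_0x$, together with a unit vector $\xi\in\R^{pD}$ tangent to $M^p$ at $w_0x$.

\begin{lemma}\label{l:random}
There is $C_1=C_1(M,S)$ with the following property. Let $\|F'-F\|_S\le\tau/2$ and $\sigma\le\Lambda^{-C_1}$, and consider at most $\sigma^{-8d}$ tests for $F'$. Then there is $F''\in\cV$ with $\|F''-F'\|_S\le\Lambda^C\sigma$ such that, for $F''$, every test has an index $i$ with
\[
|\xi\cdot(w_ix-w_0x)|>\sigma^{3/2}.
\]
\end{lemma}

\begin{proof}
Choose at most $\Lambda^C$ vector fields $X_\alpha$, with supports of diameter less than $\rho$ and $C^{S+1}$ norms at most $\Lambda^C$, such that every unit covector has absolute value at least $1/C$ on one of them. Let $\theta_{j,\alpha}$ be independent and uniform in $[-\sigma,\sigma]$. Define $F_\theta$ by replacing $f_j'$ with $f'_j\circ\exp(\sum_\alpha\theta_{j,\alpha}X_\alpha)$ for $j=1,2$. Then $\|F_\theta-F'\|_S\le\Lambda^C\sigma$, so $F_\theta\in\cV$ if $C_1$ is large.

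Fix a test. By \eqref{e:bounds} and the chain rule, the second derivatives of $\theta\mapsto (w_i)_{F_\theta}(x)$ are at most $\Lambda^C$. Hence, for $F_\theta$,
\[
\xi\cdot(w_ix-w_0x)=\lambda_i(\theta)+O(\Lambda^C\sigma^2),
\]
where $\lambda_i$ is the affine approximation at $\theta=0$. We claim that for each $i\geq 1$ there is a coordinate $\theta^{(i)}$ of $\theta$ such that
\begin{equation}\label{e:triang}
|\partial\lambda_i/\partial\theta^{(i)}|\ge\Lambda^{-C},\qquad \partial\lambda_{i'}/\partial\theta^{(i)}=0\quad\text{for } i'>i.
\end{equation}

Since $w_ix$ is close to $w_0x$, some component $\xi_e$ of $\xi$ defines a covector of norm at least $1/4$ at $w_ix_e$. Pull it back along $w_i$ to the vertex $z=w_i|_{t_i}x_e$. The result has norm at least $\Lambda^{-C}$, so it has absolute value at least $\Lambda^{-C}$ on some $X_\alpha(z)$. Let $\sff_j$ be the symbol with which $w_i$ leaves $z$, and put $\theta^{(i)}=\theta_{j,\alpha}$.

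The words $w_0$, $w_i$ and $w_{i'}$ with $i'>i$ all pass through $z$ at time $t_i$. By isolation, none of their other vertices lies in the support of $X_\alpha$. If $t_i>0$, they arrive at $z$ by $\sff_1$ or $\sff_2$, and not by an inverse symbol. The words $w_0$ and $w_{i'}$ leave $z$ by $\sff_{3-j}$. So the only step that depends on $\theta^{(i)}$ is the step of $w_i$ leaving $z$. This proves \eqref{e:triang}.

If the test fails for $F_\theta$, then $|\lambda_i(\theta)|\le2\sigma^{3/2}$ for all $i$. Integrate over $\theta^{(1)},\theta^{(2)},\dots$ in this order. By \eqref{e:triang}, the probability of failure is at most $(\Lambda^C\sigma^{1/2})^N\le\sigma^{N/3}$. Since $N/3>8d$, some $\theta$ passes all the tests.
\end{proof}

\subsection{Most times are isolated}

\begin{proposition}\label{p:good}
There are arbitrarily large $L$, with numbers $\rho\geq e^{-\eps L}$ that tend to zero as $L\to\infty$, and tuples $F'$ with $\|F'-F\|_S\le\tau/4$, such that the following holds for $F'$. At least half of the words in $\cA^L$ are $\rho$-good for $x$, whenever
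\begin{itemize}
\item $x\in M$, or
\item $x\in M^2$ and $\dist(vx_1,vx_2)>\rho$ for all products $v$ of at most $L$ letters.
\end{itemize}
\end{proposition}

\begin{proof}
We first reduce the statement to a non-concentration estimate, and then prove this estimate by induction on scales.

\medskip
{\bf Step 1.} (short returns)
Choose $n_0$ such that $16\ell/(n_0-1)\le1/800$ and $(4n\ell+1)2^{-n}\le n^{-2}$ for all $n\ge n_0$. Choose $F^0$ as in Lemma~\ref{l:stab}, with $\|F^0-F\|_S\le\tau/8$.

Fix $g\ne1$ and $x,y\in M$. If $w\in\cA^t$ satisfies $gwx=wy$ for $F^0$, then $w^{-1}gw$ belongs to a coset of the stabilizer of $x$. This leaves $O(t)$ values for $w^{-1}gw$. For each value, $w$ belongs to a coset of the centralizer of $g$. So there are $O(t^2)$ such words $w$, uniformly in $x$ and $y$. By compactness of $M^2$ there are therefore $t_0$ and $\rho_0>0$ such that, for all tuples $C^0$ close to $F^0$ and all $x,y\in M$,
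\begin{equation}\label{e:short}
\PP\big(\dist(g\,w|_tx,\;w|_ty)\le\rho_0\text{ for some }g\ne1\text{ with }|g|\le n_0\ell\big)\le\tfrac1{3200}
\end{equation}
for $t=t_0$. Conditioning on the first $t-t_0$ letters extends this to all $t\ge t_0$.

\medskip
{\bf Step 2.} (reduction)
Say that a tuple has \emph{property $(L,\delta)$} if
\[
\PP\big(\dist(w|_nx,y)\le\delta\big)\le n^{-2}\qquad\text{for all }x,y\in M\text{ and } n_0\le n\le L.
\]
Suppose that a tuple in $\cV$ satisfies \eqref{e:short} and has property $(L,\delta)$, where $\delta\le\rho_0$ and $L\ge400t_0$. We claim that at least half of the words in $\cA^L$ are $\rho$-good for each $x$ as in the statement, with $\rho=\delta/C_0$.

Fix $t\ge t_0$ and a vertex $w|_tx_e$. Every vertex has the form $g\,w|_{t'}x_{e'}$, where $g$ is one of at most $2\ell$ proper initial segments of a letter. Suppose $|t-t'|\ge n_0$, and condition on the first $\min(t,t')$ letters. Property $(L,\delta)$ shows that the two vertices are $\rho$-close with probability at most $|t-t'|^{-2}$. Summing over $e,e',g,t'$ gives at most $16\ell/(n_0-1)\le1/800$.

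If $|t-t'|<n_0$, the second vertex is $g'w|_tx_{e'}$ with $|g'|\le n_0\ell$. The vertices with $g'\ne1$ contribute at most $4/3200$, by \eqref{e:short}. The vertex with $g'=1$ and $e'\ne e$ is far away by the assumption on $x$.

So $t$ fails to be isolated with probability at most $1/400$. The expected number of non-isolated times is at most $t_0+L/400\le L/200$, and Markov's inequality proves the claim.

\medskip
{\bf Step 3.} (induction)
Fix a large $L_0$. For $F^0$, at most $4n\ell+1$ words in $\cA^n$ send $x$ to $y$. By compactness, $F^0$ has property $(L_0,\delta_0)$ for all small $\delta_0>0$. We take $\delta_0\le\min(\rho_0,1/C_0)$ very small, and define
\[
m_j=\lfloor\sqrt{L_j}\rfloor,\qquad L_{j+1}=\lfloor2^{m_j/5}\rfloor,\qquad \sigma_j=(\delta_je^{-L_j})^{C_2},\qquad\delta_{j+1}=\sigma_j^2,
\]
where $C_2=C_2(M,S)$ is large. We construct tuples $F^j$ with property $(L_j,\delta_j)$ and $\|F^{j+1}-F^j\|_S\le\delta_j$. As $\delta_0$ is small, they all satisfy \eqref{e:short} and lie within $\tau/4$ of $F$.

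Suppose that $F^j$ is constructed. Write $m=m_j$, $\sigma=\sigma_j$ and $\rho=\delta_j/C_0$. Note that $\Lambda(m,\rho)\le\Lambda(L_j,\rho)\le(e^{L_j}/\delta_j)^3$. Take a $\sigma^2$-net in $M$ with at most $C\sigma^{-2d}$ points, and assign to each $x\in M$ a nearest net point $\bar x$. Call a word in $\cA^m$ \emph{usable at $x$} if it is $\rho$-good for $\bar x$ with respect to $F^j$. By Step 2, at least half of the words are usable at each point.

Consider all $\rho$-combs in $\cA^m$ at net points whose endpoints lie within $\sigma^{1/2}$ of the endpoint of $w_0$. Choose any unit tangent vector $\xi$ for each. This gives at most $C\sigma^{-2d}2^{m(N+1)}\le\sigma^{-8d}$ tests. Let $F^{j+1}$ be given by Lemma~\ref{l:random}. If $C_2$ is large, then $\|F^{j+1}-F^j\|_S\le\delta_j$, and $F^{j+1}$ has property $(L_j,\delta_j/2)$ by \eqref{e:bounds}. Moreover, for $F^{j+1}$ and all $x,y\in M$,
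\begin{equation}\label{e:mult}
\#\{w\in\cA^m\text{ usable at }x:\ \dist(wx,y)\le\sigma^{3/2}/4\}<2^{m/2}.
\end{equation}
Otherwise Lemma~\ref{l:comb} gives a comb at $\bar x$ whose endpoints for $F^{j+1}$ are within $\sigma^{3/2}$ of each other. By \eqref{e:bounds} this comb is one of the tests, a contradiction.

Now let $L_j<n\le L_{j+1}$, and divide the last $m^2$ letters of $w|_n$ into $m$ blocks of length $m$. Given the earlier letters, each block is usable at its starting point with probability at least $1/2$. So with probability at least $1-2^{-m}$ some block is usable.

Fix a block and condition on all letters outside it. If $\dist(w|_nx,y)\le\delta_{j+1}$, then the block ends within $e^{m^2}\delta_{j+1}\le\sigma^{3/2}/4$ of a point determined by the conditioning. By \eqref{e:mult}, the probability that this happens and the block is usable is at most $2^{-m/2}$. Altogether,
\[
\PP\big(\dist(w|_nx,y)\le\delta_{j+1}\big)\le2^{-m}+m2^{-m/2}\le n^{-2}.
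\]
So $F^{j+1}$ has property $(L_{j+1},\delta_{j+1})$.

Finally, $L_{j+1}/L_j\to\infty$ and $\log\delta_{j+1}^{-1}=2C_2(\log\delta_j^{-1}+L_j)$. Hence $\log\delta_j^{-1}=o(L_j)$. By Step 2 the proposition holds with $F'=F^j$, $L=L_j$ and $\rho=\delta_j/C_0$ for all large $j$.
\end{proof}

\section{A loop that can be prescribed}\label{s:loop}

A \emph{ball} in $M$ is an open round ball in a chart, and $\lambda B$ denotes the concentric ball with $\lambda$ times the radius.

\begin{proposition}\label{p:loop}
Let $\cU\subset\cN$ be open and nonempty, and let $q\ge0$ and $\rho_1>0$. There are $F\in\cU$, a word $\gamma\ne1$, an index $j\in\{1,2\}$, a ball $B$, and balls $B_0,\dots,B_q$ with disjoint closures contained in $B$, with the following properties.
\begin{enumerate}
\item For $\varphi\in G$ supported in $B$, let $F_\varphi$ be obtained from $F$ by replacing $f_j$ with $f_j\varphi$. Then $\gamma_{F_\varphi}=\varphi$ on $B$.
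\item For every tuple $C^0$ close to $F$, each orbit meets all the balls $\frac12B_i$, and any two points are brought to distance less than $\rho_1$ by some word.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1.} (choice of constants)
Take $F^*\in\cU$ and $s\ge2$ such that $\cU$ contains a $C^s$ ball around $F^*$. Put $S=s+60$. We shall use the scales
\[
\sigma=2^{-\kappa L},\qquad R=\sigma^{1/20}.
\]
Consider the jets of order $S-1$, at a given point, of maps of $M^p$ whose derivatives are bounded by $\sigma^{-1}$. They can be sorted into $\sigma^{-C}$ classes so that two jets in one class differ by at most $\sigma^S$. Choose $\kappa=\kappa(M,S)>0$ such that the number of classes is at most $2^{L/4}$.

Next choose $\eps$ so small that $\Lambda\le e^{3\eps L}$ implies $\Lambda^C\le\sigma^{-1/100}$ for $C=C_1$ and for the finitely many constants $C$ below. Apply Section~\ref{s:paths} to $F^*$, $S$ and $\eps$, with $\tau$ so small that the $C^s$ ball of radius $2\tau$ around $F^*$ lies in $\cU$. Let $F'$, $L$, $\rho$ be given by Proposition~\ref{p:good}, with $L$ large. Then $\Lambda\le e^{3\eps L}$.

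Put $X_1=M$. Let $X_2$ be the set of $x\in M^2$ such that, for $F'$, we have $\dist(vx_1,vx_2)\ge\rho_1/2$ for all products $v$ of at most $L$ letters. For $x\in X_p$ there are at least $2^{L-1}$ good words, so some class of jets contains at least $2^{L/2}$ of them. Lemma~\ref{l:comb} gives:

\smallskip
\noindent $(\ast)$ \emph{For any $x\in X_p$ and any tuple in $\cV$, there is a $\rho$-comb at $x$ for $F'$ whose words have, for the given tuple, jets of order $S-1$ at $x$ within $\sigma^S$ of each other.}

\medskip
{\bf Step 2.} (small motions in every direction)
Take a $\sigma^2$-net in the set of pairs $(x,\zeta)$, where $x\in X_1\sqcup X_2$ and $\zeta$ is a unit vector tangent to $M^p$ at $x$. It can be chosen with at most $\sigma^{-8d}$ elements. For each element take a comb as in $(\ast)$, for the tuple $F'$. Let $\xi$ be the unit tangent vector at $w_0x$ such that
\[
\xi\cdot Dw_0(x)v=\lambda\,\zeta\cdot v\qquad\text{for all }v\in T_xM^p,
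\]
with $\lambda>0$. Then $\Lambda^{-C}\le\lambda\le\Lambda^C$. Let $F''$ be given by Lemma~\ref{l:random} for these tests.

Fix a test, let $i$ be the index given by the lemma, and put $g=w_0^{-1}w_i$. By \eqref{e:bounds}, for $F''$ the $1$-jet of $g$ at $x$ is within $\Lambda^C\sigma$ of the identity, and $\|g^{\pm1}\|_2\le\Lambda^C$. Since $w_ix=w_0(gx)$, Taylor's formula gives
\begin{align*}
\xi\cdot(w_ix-w_0x)&=\lambda\,\zeta\cdot(gx-x)+O(\Lambda^C\sigma^2),\\
g^{-1}x-x&=-(gx-x)+O(\Lambda^C\sigma^2).
\end{align*}
So, after replacing $g$ by $g^{-1}$ if necessary, $\zeta\cdot(gx-x)\ge\Lambda^{-C}\sigma^{3/2}$. Moving $(x,\zeta)$ by $\sigma^2$, or the tuple by $\sigma^2$ in the $C^0$ norm, changes these quantities by at most $\Lambda^C\sigma^2$.

We conclude the following, for every tuple $\tilde F$ with $\|\tilde F-F''\|_0\le\sigma^2$. For each $x\in X_p$ and each unit vector $\zeta\in T_xM^p$ there is a word $g$ with
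\begin{equation}\label{e:move}
\zeta\cdot(gx-x)\ge\sigma^{1.6},\qquad |gx-x|\le\sigma^{0.9}.
\end{equation}

Let $K\subset X_p$ be a nonempty closed set invariant under $\Gamma_{\tilde F}$. We claim that every point of $M^p$ is at distance less than $\sigma^{0.1}$ from $K$. If not, then by connectedness there is $y$ with $\dist(y,K)=\sigma^{0.1}$. Let $x\in K$ be a nearest point to $y$, and let $\zeta$ be the unit vector at $x$ pointing to $y$. By \eqref{e:move},
\[
\dist(gx,y)^2\le\dist(x,y)^2-2\sigma^{1.7}+C\sigma^{1.8}<\dist(x,y)^2 .
\]
This is impossible, because $gx\in K$.

For $p=1$ the claim says that every orbit of $\tilde F$ is $\sigma^{0.1}$-dense. For $p=2$, suppose that two points stay at distance at least $\rho_1$ under all words. By \eqref{e:bounds} the closure of the orbit of this pair lies in $X_2$. It is not $\sigma^{0.1}$-dense, since it stays away from the diagonal. This contradicts the claim, so there is no such pair.

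\medskip
{\bf Step 3.} (closing the loop)
Take any $x\in M$ and a comb as in $(\ast)$, now for the tuple $F''$. In this step words are evaluated at $F''$ unless we say otherwise. By \eqref{e:bounds} the time $t_1$ is still $\rho/2$-isolated for $w_0$ and $w_1$. Write $w_0=v_0u$ and $w_1=v_1u$, where $u=w_0|_{t_1}$, and put
\[
z=ux,\qquad\gamma=v_0^{-1}v_1\neq1 .
\]
The jet of order $S-1$ of $\gamma$ at $z$ is within $\Lambda^C\sigma^S$ of the identity, and $\|\gamma^{\pm1}\|_S\le\Lambda^C$. Let $B$ be the ball of radius $R$ in a normal chart at $z$. By Taylor's formula, the derivatives of order $n\le S$ of $\gamma^{-1}-\id$ on $3B$ are at most $\Lambda^CR^{S-n}$. A cutoff at scale $R$ gives $h\in G$, supported in $3B$ and equal to $\gamma^{-1}$ on $B$, with
\[
\|h-\id\|_s\le\Lambda^CR^{60}=\Lambda^C\sigma^3 .
\]
Let $\sff_j$ be the first symbol of $v_1$, so that $v_0$ begins with $\sff_{3-j}$. Define $F$ by replacing $f''_j$ with $f''_jh$. Then $F\in\cU$ and $\|F-F''\|_0\le\sigma^2/2$.

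Since $\Lambda^CR$ is much smaller than $\rho$, the paths of $v_0$ and $v_1$ from points of $3B$ never return to $3B$. So the passage from $F''$ to $F_\varphi$ changes only the first step of $v_1$, and no step of $v_0$. For $y\in B$ we get
\[
(v_1)_{F_\varphi}(y)=(v_1)_{F''}(h\varphi y)=(v_0)_{F''}(\varphi y)=(v_0)_{F_\varphi}(\varphi y),
\]
which is (1). Finally, choose balls $B_i\subset B$ with disjoint closures and radius a fixed multiple of $R$. As $\sigma^{0.1}=R^2$, Step 2 gives (2).
\end{proof}

\section{Dense subgroups}\label{s:proof}

\subsection{Proof of Theorem~\ref{thm B}}
We use two classical facts \cite{Th,Ba}. First, for a ball $V$, the group $\Diff_c(V)_0$ of smooth diffeomorphisms isotopic to the identity with compact support in $V$ is simple. Second, $G_0$ is generated by the groups $\Diff_c(V)_0$, where $V$ runs through any cover of $M$ by balls.

Let $\cU\subset\cN$ be open and nonempty. We shall find a tuple in $\cU$ with a nontrivial relation. We shall also find a sequence $F^n\in\cU$ such that every element of $G_0$ is the limit of a sequence of elements of $\Gamma_{F^n}$. The proof has four steps.

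\medskip
{\bf Step 1.} (a sink that attracts finite sets)
Apply Proposition~\ref{p:loop} to $\cU$, with $q=0$ and any $\rho_1$. Take $\varphi$ close to the identity, supported in $B$, and equal on $\overline{B_0}$ to a homothety of ratio less than one about the center of $B_0$. For all tuples $F'$ in a neighborhood $\cW\subset\cU$ of $F_\varphi$, the word $\gamma$ is a contraction of $\overline{B_0}$ into $B_0$. Its fixed point $o(F')$ depends continuously on $F'$.

By compactness, there are finitely many words such that each point of $M$ is sent into $\frac12B_0$ by one of them. After shrinking $\cW$, we find a new $\rho_1>0$ such that, for every $F'\in\cW$,
\begin{equation}\label{e:sink}
\text{any two $\rho_1$-close points can be sent arbitrarily close to $o(F')$ by a word.}
\end{equation}

Let $q$ be the number of monomial vector fields of degree at most three on $\R^d$. Apply Proposition~\ref{p:loop} again, to $\cW$, this $q$ and this $\rho_1$. From now on $F$, $\gamma$, $B$, $B_i$ and $F_\varphi$ refer to this second application, and $o=o(F)$.

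By \eqref{e:sink} and part (2) of the proposition, for $F$ any two points can be sent arbitrarily close to $o$ by one word. The same holds for any finite set. Indeed, suppose that words $v_n$ send all its points but one towards $o$. Passing to a subsequence, the images of the last point converge to some $y$. If $v$ sends $o$ and $y$ into a given neighborhood of $o$, then $vv_n$ sends the whole set there for large $n$.

\medskip
{\bf Step 2.} (a global relation)
We find a word $W\ne1$ such that
\begin{equation}\label{e:rel}
W_{F_\varphi}=\id\quad\text{for all $\varphi$ close to the identity and supported in $B\setminus B_0$.}
\end{equation}
Local relations are combined by an iterated commutator, a device familiar from the construction of laws in finite groups (see \cite{KT}).

Choose words $v_1,\dots,v_J$ such that the sets $V_j=(v_j)_F(\frac12B_0)$ cover $M$, and put $\gamma_j=v_j\gamma v_j^{-1}$. There is $\eta>0$ such that, for the tuples in \eqref{e:rel}, the word $\gamma_j$ is the identity on the $2\eta$-neighborhood of $V_j$.

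Let $c,c'$ be non-commuting words whose values at $F$ are very close to the identity (Lemma~\ref{l:letters}). At least one of $[\gamma_j,c]$ and $[\gamma_j,c']$ is a nontrivial word; call it $g_j$. Define
\[
W_1=g_1,\qquad W_j=[W_{j-1},g_j],\qquad W=W_J,
\]
where we replace $g_j$ by its conjugate under $c$ or $c'$ if this is needed to make $W_j\ne1$. One of the three choices works. Otherwise $c$ and $c'$ would both lie in the cyclic centralizer of $W_{j-1}$.

If $c_F$, $c'_F$ and then $\varphi$ are close enough to the identity, each $g_j$ moves points by less than $4^{-J}\eta$ and is the identity on the $\eta$-neighborhood of $V_j$. The word $W$ is a product of at most $4^J$ factors $g_i^{\pm1}$, and it becomes trivial if all factors $g_j^{\pm1}$ are deleted, for any one $j$. Starting from a point of $V_j$, the successive images under these factors stay within $\eta$ of it, so the factors $g_j^{\pm1}$ have no effect. Hence $W$ fixes every point, and \eqref{e:rel} holds. With $\varphi=\id$ this proves part (3) of the theorem.

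\medskip
{\bf Step 3.} (an element with small support)
We make a number of choices, in the following order. Words are evaluated at $F$.

Choose $x$ outside the orbit of $o$, and put
\[
P_0=\{vx:|v|\le|W|\},\qquad P=\{vx:|v|\le2|W|\}.
\]
For $i=1,\dots,q$, choose a word $u_i$ with $u_io\in B_i$. Choose a ball $V$ centered at $o$ so small that $u_i(\overline{3V})\subset B_i$ and that the paths of $\gamma u_i$ from $\overline{3V}$ avoid $P_0$, for all $i$. By Step 1 there is a word $u$ with $uP\subset V$.

Now choose a neighborhood $\Omega$ of $P_0$ so small that:
\begin{itemize}
\item the paths of the words $\gamma u_i$ from $\overline{3V}$ avoid $\overline\Omega$;
\item the compact set $E$ of points whose $W$-path meets $\overline\Omega$ satisfies $uE\subset V$.
\end{itemize}
The second condition can be met because a point whose $W$-path meets $P_0$ lies in $P$.

There are $h_1,\dots,h_k\in G$, supported in $\Omega$ and arbitrarily close to the identity, such that the tuple $F^\infty=(f_1h_1,\dots,f_kh_k)$ satisfies $W_{F^\infty}\ne\id$. To see this, take $F^\sharp$ as in Lemma~\ref{l:stab} and very close to $F$. Cut off $f_i^{-1}f_i^\sharp$, so that $F^\infty$ agrees with $F^\sharp$ on a fixed neighborhood of $P_0$. Then $W_{F^\infty}=W_{F^\sharp}$ near $x$, and this map has only countably many fixed points. We take the $h_i$ so close to the identity that $F^\infty\in\cW$, $o(F^\infty)\in V$ and $u_{F^\infty}(E)\subset V$.

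Let $Z_1,\dots,Z_q$ be vector fields with compact support in $2V$ that agree, near $\overline V$, with the monomial vector fields of degree at most three. Put
\[
Y=\sum_{i=1}^q\big((u_i)_F\big)_*Z_i,\qquad\varphi_n=\exp(Y/n).
\]
The $i$-th summand is supported in $B_i$. Let $F^n$ be obtained from $F_{\varphi_n}$ by composing its generators on the right with $h_1,\dots,h_k$. Then $F^n\to F^\infty$. The following two statements hold for large $n$.

\smallskip
(a) \emph{The maps $\psi_n=(uWu^{-1})_{F^n}$ are supported in a fixed compact subset of $V$ and converge to a diffeomorphism $\psi\ne\id$.}

Indeed, by \eqref{e:rel}, $W_{F^n}$ fixes every point whose $W$-path for $F_{\varphi_n}$ avoids $\Omega$. The other points lie in an arbitrarily small neighborhood of $E$ when $n$ is large.

\smallskip
(b) \emph{There are vector fields $Z_{i,n}\to Z_i$, supported in $2V$, such that for every integer $m$ the map $(u_i^{-1}\gamma^mu_i)_{F^n}$ agrees on $\overline{2V}$ with $\exp(\frac mnZ_{i,n})$.}

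Indeed, for $F_{\varphi_n}$ the $\gamma$-paths from $(u_i)_F(3V)$ avoid $\Omega$. So $\gamma_{F^n}=\varphi_n$ on this set, which is invariant under $\varphi_n$. Moreover $(u_i)_{F^n}\to(u_i)_{F^\infty}$, and this limit equals $(u_i)_F$ on $3V$. We may therefore take for $Z_{i,n}$ the image of $Z_i$ under $(u_i)_{F^n}^{-1}(u_i)_F$.

\medskip
{\bf Step 4.} (the limit group)
Let $H$ be the set of limits in $G$ of sequences $g_n\in\Gamma_{F^n}$. Let $H'\subset H$ be the set of limits of such sequences with all $g_n$ supported in $\overline{2V}$. Both are closed subgroups of $G$, by a diagonal argument. By (a) we have $\psi\in H'$.

The conjugate of a map supported in $\overline{2V}$ depends only on the restriction of the conjugating map to $\overline{2V}$. So (b), with $m=\lfloor tn\rfloor$, shows that the flows $\exp(tZ_i)$ normalize $H'$. The normalizer of $H'$ is a closed subgroup of $G$. By the product and commutator formulas for flows, the vector fields whose flows lie in it form a Lie algebra $\mathfrak n$.

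The monomial fields of degree at most three generate the Lie algebra of all polynomial vector fields. This follows from the identities, with $i\ne j$,
\begin{gather*}
[x_i^2\partial_i,x_i^n\partial_i]=(n-2)x_i^{n+1}\partial_i,\qquad [x_j^2\partial_j,x_j^n\partial_i]=nx_j^{n+1}\partial_i,\\
[x_j^n\partial_i,Q\,\partial_i]=x_j^n(\partial_iQ)\,\partial_i .
\end{gather*}
Hence any vector field $Z$ with compact support in $V$ is a $C^\infty$ limit on $\overline V$ of fields $Z^{(j)}\in\mathfrak n$. If $\chi\in H'$ has compact support in $V$, then
\[
\exp(Z^{(j)})\,\chi\,\exp(-Z^{(j)})\longrightarrow\exp(Z)\,\chi\,\exp(-Z),
\]
because the flow of $Z$ keeps the support of $\chi$ in a compact subset of $V$. So the group $H''$ of elements of $H'$ with compact support in $V$ is normalized by all these maps $\exp(Z)$.

The maps $\exp(Z)$ generate a nontrivial normal subgroup of $\Diff_c(V)_0$, hence all of it. Therefore $H''\cap\Diff_c(V)_0$ is normal in $\Diff_c(V)_0$. It is nontrivial, since it contains the commutator of $\psi$ with any element of $\Diff_c(V)_0$, and $\psi\ne\id$ does not commute with all of them. By simplicity, $H\supset\Diff_c(V)_0$.

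The group $H$ also contains $\Gamma_{F^\infty}$. By \eqref{e:sink} every orbit of $F^\infty$ accumulates on $o(F^\infty)\in V$, so the images of $V$ under $\Gamma_{F^\infty}$ cover $M$. It follows that $H\supset G_0$, as required.

\medskip
To finish, let $O$ be a nonempty open subset of $G_0$. The set of $F\in\cN$ with $\Gamma_F\cap O\ne\emptyset$ is open. It meets every nonempty open set $\cU\subset\cN$, since it contains $F^n$ for large $n$. Intersecting these sets over a countable basis of $G_0$ proves part (2) of Theorem~\ref{thm B}. \qed

\subsection{Proof of Theorem~\ref{thm A}}
Let $U$ be as in Lemma~\ref{l:zass}. By Lemma~\ref{l:letters}, every smooth tuple in $U^k$ belongs to $\cN$. Let $O\subset\Diff_0^r(M)$ be open and nonempty; it meets $G_0$. The $C^r$ tuples in $U^k$ whose group meets $O$ form an open set. This set is dense, by Theorem~\ref{thm B} and the density of smooth tuples. Intersect these sets over a countable basis of $\Diff^r_0(M)$. \qed

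\section{Robust minimality and stable ergodicity}\label{s:appl}

By Theorem~\ref{thm B}, any open condition on finitely many elements of $G_0$ that can be satisfied at all is satisfied by suitable words, for an open and dense set of tuples in $\cN$. We apply this to the blending regions of \cite{HN} and to the criterion of \cite{FNR}.

\begin{proof}[Proof of Corollary~\ref{cor C}]
Let $F\in\cN$ be such that the closure of $\Gamma_F$ contains $G_0$, and fix a small ball $V$. There are finitely many elements of $G_0$ that contract $\overline{2V}$ into $2V$ and whose images of $V$ cover $\overline V$. There are finitely many others whose images of $V$ cover $M$ and whose preimages of $V$ cover $M$. These conditions are $C^1$ open. So they are satisfied by words in $f_1^{\pm1},\dots,f_k^{\pm1}$, and remain so when these $2k$ generators are perturbed.

As in \cite{HN}, they imply minimality. Each point of $V$ lies in the image of $V$ under arbitrarily long compositions of the contractions, so an orbit that enters $V$ is dense in $V$. Every orbit enters $V$, and the images of $V$ cover $M$.

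For ergodicity we use the following result \cite[Theorem A]{FNR}. Suppose that a group of $C^{1+\alpha}$ diffeomorphisms acts minimally. Suppose also that for each unit vector $v\in T_xM$ it contains an element $g$ such that $D_xg$ expands all nonzero vectors and $|\det D_xg|^{-1/d}D_xg$ has norm less than one on $v^\perp$. Then finitely many elements of the group generate a stably ergodic iterated function system.

For each $v$ the group $G_0$ contains such an element, since any linear map of $T_xM$ with positive determinant is the derivative of an element of $G_0$ fixing $x$. The condition is open, so $\Gamma_F$ contains one too. Thus the system generated by $f_1^{\pm1},\dots,f_k^{\pm1}$ is stably ergodic.

Robust minimality and stable ergodicity are open by definition, and the tuples $F$ considered above are dense in $\cN$ and in the spaces of Theorem~\ref{thm A}. This proves the first assertion.

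Finally, topologically conjugate tuples satisfy the same relations. The tuples without relations are dense in $\cN$ by Lemma~\ref{l:stab}, and those with a relation are dense by Theorem~\ref{thm B}. So no tuple in $\cN$ is conjugate to all nearby tuples.
\end{proof}

\end{document}
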